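\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\ep}{\epsilon}
\newcommand{\tl}{\tilde}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

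\begin{document}

\title[Quasi-Ergodicity of Point Vortices]{The Quasi-Ergodic Hypothesis for Identical Point Vortices in the Mean-Field Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On bounded time intervals, $N$ identical point vortices in the mean-field scaling follow the 2D Euler equation, and so they respect infinitely many conservation laws. Onsager's statistical theory presumes that over longer intervals only the energy, the center of vorticity and the moment of inertia survive. We prove the topological form of this presumption. Fix any energy above the minimum. For every large $N$ we construct a solution of the unperturbed planar system, lying exactly on that energy surface, whose empirical measures fill out, as $N\to\infty$, the whole set of probability measures that the three conservation laws allow. In particular, any two bounded vorticities with the same invariants are joined by trajectories whose modulated energy vanishes at both ends, and the mean-field limit is uniform in time only for the Rankine vortex. The proof uses a chaotic cluster of four of the vortices, carrying negligible energy, to steer all the others.
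\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Point Vortex Model and Onsager's Hypothesis}
Identify the plane with $\C$. The motion of $N$ point vortices, each of circulation $1/N$, is governed by
\begin{equation}\label{eq:PVM}
\dot{\bar\zeta}_j=\frac1{2\pi\ii N}\sum_{l\ne j}\frac1{\zeta_j-\zeta_l},\qquad 1\le j\le N.
\end{equation}
The center of vorticity, the moment of inertia and the energy are conserved, and solutions are global. After a translation and a dilation, every solution lies on one of the \emph{energy surfaces}
\[
\Sigma_{N,E}=\Big\{\zeta\in\C^N:\ \sum_j\zeta_j=0,\quad \frac1N\sum_j|\zeta_j|^2=1,\quad -\frac1{N^2}\sum_{j<l}\ln|\zeta_j-\zeta_l|=E\Big\}.
\]
The macroscopic state is the empirical measure $\omega_N(t)=\frac1N\sum_j\delta_{\zeta_j(t)}$.

There are two classical descriptions of $\omega_N$ for large $N$. The first is the mean-field limit: $\omega_N$ approximately solves the incompressible Euler equation. That equation only rearranges vorticity. It can never raise the maximum of the vorticity, and it has many nonlinearly stable steady states, such as the radially decreasing ones \cite{MP}.

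The second is the theory of Onsager \cite{On}, which predicts the long-time state from the microcanonical measure on the energy surface. It rests on an ergodic hypothesis; see \cite{ESr} for the history. For it to be correct, the extra constraints of the Euler equation must eventually be forgotten, and no other macroscopic constraint may take their place.

To make this precise, put $\En(\mu)=-\frac12\iint\ln|x-y|\,d\mu(x)d\mu(y)$ and define the \emph{macroscopic energy shell}
\[
\Sh_E=\Big\{\mu\in\mathcal P(\C):\ \int x\,d\mu=0,\quad\int|x|^2d\mu\le1,\quad\En(\mu)\le E\Big\}.
\]
Inequalities appear because inertia and energy are only lower semicontinuous. All limits of empirical measures of points of $\Sigma_{N,E}$ belong to $\Sh_E$ (Lemma \ref{lem:shell}). The least possible energy is $E_0=\frac18-\frac14\ln2$, and $\Sh_{E_0}$ consists of the \emph{Rankine vortex}, the uniform measure on the disc $B(0,\sqrt2)$. The \emph{quasi-ergodic hypothesis}, in its mean-field form, asks for single trajectories that come close to every element of $\Sh_E$.

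\subsection{Prior Results}
Schochet \cite{Sc} showed that limits of $\omega_N$ are weak solutions of the Euler equation. Serfaty \cite{Se} proved quantitative convergence to regular solutions by means of the modulated energy
\[
\mathfrak F_N(\zeta,\omega)=-\frac1{2\pi}\iint_{x\ne y}\ln|x-y|\,d(\omega_N-\omega)(x)\,d(\omega_N-\omega)(y).
\]
Our starting point is the theorem of Rosenzweig \cite{Ro}. If $\omega^0$ is a bounded probability density with a logarithmic moment and $\mathfrak F_N(\zeta(0),\omega^0)\to0$, then $\omega_N$ converges to the Yudovich solution with datum $\omega^0$, uniformly on bounded time intervals.\footnote{The vortices in \cite{Ro} turn in the opposite sense. A reflection exchanges the two conventions.} See \cite{HRS,NS} for later developments and \cite{CR} for longer time intervals near stable states. None of these results says where the system can go once it has left the Euler solution.

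On the statistical side, the limit of the microcanonical ensemble has been studied in \cite{ESp,CLMP,KL}. These works do not involve the dynamics. For fixed $N$, Khanin \cite{Kh} found sets of positive measure filled by quasi-periodic motions, so ergodicity in the strict sense fails in general. Four vortices can move chaotically \cite{Zi,AP,CMNO}, but this is a local statement in phase space.

Drift across an energy surface is the subject of Arnold diffusion \cite{Ar}. We borrow from that field the idea of using a horseshoe as a switch that drives the remaining degrees of freedom, and of combining it with conservation of volume \cite{BG,NP,GT,GLS}. For a recent application to a concrete system, see \cite{CFG}. In those works the dimension is fixed and the perturbation parameter may be taken as small as one likes. We do not have this freedom. Finally, Shnirelman \cite{Sh} studied the related problem of joining Euler flows of equal energy and momentum by a small external force.

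\subsection{Overview of Main Results}
Let $W_1$ denote the Wasserstein distance.

\begin{thm}[Main result I]\label{thm:main}
Let $E>E_0$, $\ep>0$ and $\mu_0,\dots,\mu_{n_*}\in\Sh_E$. For every sufficiently large $N$ there are a solution of \eqref{eq:PVM} on $\Sigma_{N,E}$ and times $0=t_0\le t_1\le\dots\le t_{n_*}\le\exp(6N^{3/2})$ such that
\begin{equation}\label{eq:visit}
W_1(\omega_N(t_i),\mu_i)<\ep,\qquad 0\le i\le n_*.
\end{equation}
Consequently, for every $\mu_0\in\Sh_E$ there are solutions on $\Sigma_{N,E}$ such that $\omega_N(0)\to\mu_0$ and the orbit $\{\omega_N(t):t\ge0\}$ converges to $\Sh_E$ in the Hausdorff distance associated with $W_1$.
\end{thm}

No force, noise or perturbation of the Hamiltonian is used, and all circulations are equal. The next statement shows that the transitions need no reserve of energy at small scales.

\begin{cor}[Main result II]\label{cor:main}
Let $\omega^0$ and $\omega^1$ be bounded probability densities with center $0$, second moment $1$ and the same energy $E>E_0$. Let $\omega$ be the Yudovich solution with datum $\omega^0$.
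\begin{enumerate}[(i)]
\item There are solutions on $\Sigma_{N,E}$ and times $t_N\le\exp(6N^{3/2})$ such that $\omega_N(0)\to\omega^0$, $\omega_N(t_N)\to\omega^1$ and
\[
\mathfrak F_N(\zeta(0),\omega^0)\to0,\qquad\mathfrak F_N(\zeta(t_N),\omega^1)\to0.
\]
\item There are solutions on $\Sigma_{N,E}$ with $\mathfrak F_N(\zeta(0),\omega^0)\to0$ and $\liminf_N\sup_{t\ge0}W_1(\omega_N(t),\omega(t))>0$.
\end{enumerate}
\end{cor}

\begin{remark}
By \cite{Ro}, the solutions in (i) follow $\omega$ on every bounded time interval. Yet $\omega^0$ may be a stable radial vortex and $\omega^1$ an unrelated unsteady flow. Part (ii) is sharp. If $\omega^0$ is the Rankine vortex, the proof of Lemma \ref{lem:shell} shows that all solutions on $\Sigma_{N,E_N}$ with $E_N\to E_0$ converge to it uniformly in time.
\end{remark}

\begin{remark}
The initial data satisfying \eqref{eq:visit} form a nonempty open subset of $\Sigma_{N,E}$, which may have very small measure. We prove that no macroscopic obstruction to Onsager's hypothesis exists. We do not prove that \emph{typical} data relax to equilibrium.
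\end{remark}

\subsection{Road Map of Proofs of Main Results}
We gather four vortices into a cluster of size $\rho=\exp(-N^{3/2})$. Its energy is $O(N^{-1/2})$. The cluster moves quickly and chaotically, and it acts on the other vortices through its multipole moments.

The main difficulty is that a cluster of negligible energy cannot be the fastest object on the energy surface, since $\Sigma_{N,E}$ contains pairs at distance $e^{-cN^2}$. Control is lost if any such close approach occurs. We know nothing about the long-time motion of the other vortices, and Poincar\'e recurrence does not keep them away from these approaches. The proof has four parts.
\begin{enumerate}[(S1)]
\item \emph{Steering.} By timing the excursions of the cluster along a homoclinic orbit, we make its first $N^{3/5}$ multipole moments follow any small prescribed signal, with a bounded error in the time integral.
\item \emph{Shadowing.} We record all iterated integrals of this error in a nilpotent group and keep them bounded by feedback. As a result, true solutions follow the orbits of an exactly volume-preserving control system, for any length of time, as long as these avoid a small bad set. This combines nilpotent motion planning \cite{LS} with the error feedback of sigma-delta quantization \cite{DD}.
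\item \emph{Flux.} The relative flux of volume into the bad set is about $\rho^{2.08}$, while the quadrupole control has strength $\rho^2$. The set of points reachable without meeting the bad set is therefore almost invariant under two explicit vector fields.
\item \emph{Transport.} Brackets of these two fields produce multipole flows of any fixed order. By Runge's theorem such flows carry discs of vortices along any path that respects the conservation laws. Runge's theorem is used in a similar way in \cite{GH}.
\end{enumerate}

\subsection{Organization of the Article}
Section \ref{sec:pre} fixes the parameters and treats iterated integrals. Sections \ref{sec:cl}, \ref{sec:sh} and \ref{sec:key} contain (S1), (S2) and (S3). Section \ref{sec:MR} contains (S4) and the proofs of the main results.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic Notation}
From now on we divide time by $2\pi N$, so that $\dot{\bar\zeta}_j=-\ii\sum_{l\ne j}(\zeta_j-\zeta_l)^{-1}$ and each vortex has circulation $1$. The number $N$ is always large, and
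\begin{equation}\label{eq:par}
\rho=e^{-N^{3/2}},\qquad d=\rho^{0.78},\qquad d_3=\rho^{0.52},\qquad k=\lceil N^{3/5}\rceil,\qquad\sigma=k^{-k},\qquad L=e^{k^2\ln^2k}.
\end{equation}
Constants $C$ are absolute, except in Section \ref{sec:MR}. A quantity is \emph{moderate} if it is at most $\exp(Ck^2\ln k)$. Thus any moderate quantity is $L^{o(1)}$. We write $A\la A'$, or $A=\tl O(A')$, if $|A|\le\exp(CN^{4/3})A'$. Note that $L\la1$, and that the implied factors are $\rho^{-o(1)}$.

\subsection{The Energy Shell}
We use two classical facts \cite{ST}. The functional $\En$ is convex on probability measures with finite second moment. Among those with second moment at most $1$, its only minimizer is the Rankine vortex.

\begin{lemma}\label{lem:shell}
The set $\Sh_E$ is compact for $W_1$, and $\sup_{\zeta\in\Sigma_{N,E}}W_1(\omega_N,\Sh_E)\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
Centered measures with second moment at most $1$ form a compact set. Let $\En_M$ be the energy with kernel $\min(-\ln|x-y|,M)$. It is continuous for $W_1$ and increases to $\En$ as $M\to\infty$. On $\Sigma_{N,E}$ we have $\En_M(\omega_N)\le E+M/N$. Both claims follow.
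\end{proof}

\subsection{Signatures}
Regard $V=\{u=(u_2,\dots,u_k)\in\C^{k-1}\}$ as a real vector space with standard basis $e_1,\dots,e_{2k-2}$. We call these the \emph{control letters} and add one more letter $e_0$. Consider the real algebra of noncommutative polynomials in all these letters, modulo words of length greater than $k$, with the $\ell^1$ norm. Its dimension is at most $(2k)^k$. Let $\g$ be the Lie algebra generated by the letters, $\g_0$ the ideal of elements with zero $e_0$-coefficient, and $G=\exp\g$. The \emph{rotations} $u_p\mapsto e^{\ii p\alpha}u_p$, $e_0\mapsto e_0$ act on all these objects by automorphisms.

The \emph{signature} \cite{Ch} of a control $u:[0,\ell]\to V$ is $\Sig(u)=g(\ell)\in G$, where $g'=g(e_0+u)$ and $g(0)=1$. Concatenating controls multiplies their signatures. Suppose that $\ell$ and $\|u\|_\infty$ are at most $k^{Ck}$. Then the parts of degree $j$ of $g$, $g^{-1}$ and $\log g$ have norm at most $k^{Ckj}$, so all three norms are moderate. For two such controls, integrating $(g\tl g^{-1})'=g(u-\tl u)\tl g^{-1}$ by parts gives
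\begin{equation}\label{eq:sig}
|\Sig(u)-\Sig(\tl u)|\le(\text{moderate})\cdot\sup_{s\le\ell}\Big|\int_0^s(u-\tl u)\Big|.
\end{equation}

\begin{lemma}\label{lem:int}
There are $\ell\in[1,k^{Ck}]$, a rotation-invariant $g_*\in G$ with $e_0$-coefficient $\ell$, and $\delta_*>0$ with $1/\delta_*$ moderate, such that the following holds. Every $g\in G$ with $e_0$-coefficient $\ell$ and $|g-g_*|\le\delta_*$ is the signature of a control on $[0,\ell]$ with $|u|\le1$.
\end{lemma}
\begin{proof}
To a control associate the quadratic form $\Gamma(\lambda)=\sum_{a\ge1}\int\lambda(\Ad_{g(s)}e_a)^2ds$ on $\g_0^*$. Passing between the $\ell^1$ and Euclidean norms costs only moderate factors. Until the last step, all controls satisfy $|u|\le1/2$.

Let $\lambda\in\g_0^*$ have norm $1$. By Dynkin's formula, each $x\in\g_0$ is a combination of brackets $\ad_{e_{a_1}}\cdots\ad_{e_{a_j}}e_a$ with $j<k$ and $a\ge1$, with coefficients of total modulus at most $|x|$. Hence there are $b_1,\dots,b_j$, each of the form $e_0$ or $e_0+e_{a'}/2$, with $|\lambda(\ad_{b_1}\cdots\ad_{b_j}e_a)|\ge4^{-k}$. The number inside the modulus is the coefficient of $t_1\cdots t_j$ in the polynomial $\lambda(\Ad(e^{t_1b_1}\cdots e^{t_jb_j})e_a)$, which has degree at most $k$. By Markov's inequality in each variable, the modulus of this polynomial is at least $(8k^2)^{-k}$ somewhere on $[0,1]^j$.

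Apply this to $\lambda\circ\Ad_{\Sig(u)}$, and note that the integrand of $\Gamma$ has a moderate Lipschitz constant. We obtain $\ep>0$, with $1/\ep$ moderate, such that for every unit $\lambda$, any control of length at most $(2k)^{2k}$ can be prolonged by a length at most $k$ so that $\Gamma(\lambda)$ increases by at least $2\ep$. Start from the empty control. Whenever $\Gamma$ has an eigenvalue below $\ep$, prolong the control using the corresponding eigenvector. Each such step at least doubles $\det(\ep+\Gamma)$. The process therefore stops after at most $C(2k)^kk^2\ln k$ steps, before the length reaches $(2k)^{2k}$. At that point $\Gamma\ge\ep$.

Next we symmetrize. Let $\mathsf R$ be the rotation by $2\pi/\nu$, where $\nu=k^2+1$. Replace $u$ by the concatenation of $u,\mathsf Ru,\dots,\mathsf R^{\nu-1}u$. Suppose that $\log\Sig(u)=x+y$, where $x$ is invariant and $y$ has zero average under rotations and only terms of degree at least $j$. All weights of the action have modulus less than $\nu$, so $\sum_l\mathsf R^ly=0$. By the Baker--Campbell--Hausdorff formula, the new logarithm is $\nu x$ modulo terms of degree at least $j+1$. After $k$ repetitions the signature $g_*$ is invariant and the length $\ell$ is at most $k^{Ck}$. We still have $\Gamma\ge\ep$, because the original control is an initial segment.

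The differential of the signature is $\delta u\mapsto(\int_0^\ell\Ad_{g(s)}\delta u\,ds)\,g_*$. Since $\Gamma\ge\ep$, it has a right inverse from $\g_0g_*$ to $L^\infty$ of moderate norm. Second derivatives are also moderate, and the inverse function theorem completes the proof.
\end{proof}

\section{The Four-Vortex Cluster}\label{sec:cl}

\subsection{Setup}
Consider four isolated unit vortices $\xi_1,\dots,\xi_4$ with $\sum\xi_l=0$, and call the time $\tau$. Their multipole moments are $M_p=\sum_l\xi_l^p$. We place three of them close together. With $\varpi=e^{2\pi\ii/3}$, write
\[
\xi_4=\tfrac34Y,\qquad\xi_l=-\tfrac14Y+\tfrac{\sigma}{\sqrt3}(a\varpi^l+b\varpi^{-l})\quad(l=1,2,3),\qquad Q=2ab,\qquad D=a^3-b^3.
\]
In this section a prime denotes $d/ds$, where $s=\tau/\sigma^2$. The equations become
\begin{equation}\label{eq:abY}
\begin{gathered}
\bar a'=-\frac{3\ii a^2}{D}+\frac{\ii\sigma^2b}{Y^2}+O(\sigma^3),\qquad
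\bar b'=\frac{3\ii b^2}{D}+\frac{\ii\sigma^2a}{Y^2}+O(\sigma^3),\\
\bar Y'=-\frac{4\ii\sigma^2}{Y}\Big(1+\frac{\sigma^2Q}{3Y^2}+O(\sigma^3)\Big),
\end{gathered}
\end{equation}
with right-hand sides analytic in $\sigma$. There are two first integrals,
\[
\iota_1=|\xi|^2-\tfrac34,\qquad\iota_2=-\ln\Big(\tfrac12|D|\prod_{l\le3}|\xi_4-\xi_l|\Big).
\]
The energy of the cluster is $-\sum_{l<m}\ln|\xi_l-\xi_m|=H_4^*+\iota_2$, with a constant $H_4^*=3\ln(1/\sigma)+O(1)$.

We use the coordinates $x=(z,\phi)=(b/a,\arg(a/Y))$, $\theta=\arg Y$ and $\iota=(\iota_1,\iota_2)$. They are regular, uniformly in small $\sigma$ and $\iota$, on compact subsets of $\{z^3\ne1\}$. On $\{\iota=0\}$ we have $|Y|=1+O(\sigma^2)$, $|D|=2+O(\sigma^2)$ and $\theta'=4\sigma^2(1+O(\sigma^2))$, and $x$ obeys a closed equation. We identify configurations that differ by a cyclic relabeling of $\xi_1,\xi_2,\xi_3$. This action is free and preserves all equations and all $M_p$.

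\subsection{A Homoclinic Orbit}
Let $\sigma=0$ and $|D|=2$. This is the integrable motion of three vortices \cite{No}. The shape $z$ satisfies
\[
\bar z'=\frac{3\ii}{|a|^2}\frac{\bar z+z^2}{1-z^3}=-2\ii\frac{1+|z|^2}{|a|^2}\partial_zK,\qquad K=\ln\frac{|D|}{(|a|^2+|b|^2)^{3/2}}=\ln\frac{|1-z^3|}{(1+|z|^2)^{3/2}}.
\]
The three points $z^3=-1$ are saddles with exponents $\pm3\sqrt3/2$. After relabeling they give one periodic orbit, $a=-b=e^{3\ii s/2}$, with multipliers $e^{\pm2\sqrt3\pi}$. On this orbit $Q+\frac\ii3Q'=0$.

\begin{lemma}\label{lem:three}
Let $\sigma=0$. Consider the solution with $a,b>0$, $a^2+b^2=2$ and $D=2$ at $s=0$. It is homoclinic to this periodic orbit, it satisfies $(\arg a)'\ge3/2$, and
\[
q_0=\int_\R\Big(Q+\frac\ii3Q'\Big)ds\ne0.
\]
\end{lemma}
\begin{proof}
Write $|a|^2=1+v$ and $|b|^2=1-v$. From $|D|=2$ we get $a^3\bar b^3=3v^2-1+\ii y$, with $y^2=v^2(3-6v^2-v^4)$. Then \eqref{eq:abY} gives
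\[
v'=-\tfrac32y,\qquad(\arg a)'=\frac34\,\frac{2+3v+v^3}{1+v},\qquad(\arg b)'=\frac34\,\frac{2-3v-v^3}{1-v}.
\]
Put $X=e^{3\sqrt3s}$ and $\beta=e^{-\ii\pi/6}$. The solution has $v>0$ and $v^2=\sqrt3X/(1+\sqrt3X+X^2)$, which proves the first two claims. Moreover,
\[
|Q|=2\sqrt{1-v^2}=2\Big|\frac{1-\ii X}{1+\beta X}\Big|,\qquad
(\arg Q)'=3+\frac{3v^2}2-\frac{3v^2}{1-v^2}=3+\Big(\arg\frac{1-\ii X}{1+\beta X}\Big)'.
\]
So $Q$ is a nonzero multiple of $e^{3\ii s}(1-\ii X)/(1+\beta X)$. With $\nu=1/\sqrt3$, it follows that $q_0$ is a nonzero multiple of
\[
\int_0^\infty\frac{X^{\ii\nu}}{(1+\beta X)^2}\,dX=\beta^{-1-\ii\nu}\frac{\pi\nu}{\sinh\pi\nu}.\qedhere
\]
\end{proof}

Let $\mathcal N$ be a fixed small neighborhood, in $x$-space, of the closure of the homoclinic orbits $(e^{\ii\vartheta}a,e^{\ii\vartheta}b)$, $Y=1$. Now let $\sigma>0$ and $\iota=0$. Taking $\phi$ as time turns the equation on $\mathcal N$ into a periodic perturbation, of size $\sigma^2$, of a planar system. The periodic orbit persists as a hyperbolic orbit $\gamma$.

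Set $\mathcal Q=Q/Y^2$, which is a function of $x$. By \eqref{eq:abY}, up to errors $O(\sigma^3)$,
\[
(\ln|D|)'=\tfrac12\sigma^2\re\mathcal Q',\qquad(|a|^2+|b|^2)'=-2\sigma^2\im\mathcal Q.
\]
Thus $K'=\frac32\sigma^2\im(\mathcal Q+\frac\ii3\mathcal Q')+O(\sigma^3)$ at points of the unperturbed homoclinic orbits. The Melnikov function is therefore $\frac32\im(e^{2\ii\vartheta}q_0)$. It has a simple zero, at which $q=e^{2\ii\vartheta}q_0$ is real and nonzero. By Melnikov's theorem \cite[Section 4.5]{GuH}, $\gamma$ has a homoclinic orbit $\gamma_h$ within $O(\sigma)$ of the corresponding unperturbed one. Along $\gamma_h$, the stable and unstable manifolds meet at an angle at least $\sigma^2/C$ on a fixed section.

\subsection{Multipole Pulses}
Each excursion along $\gamma_h$ emits a nonzero pulse in every multipole.

\begin{lemma}\label{lem:pulse}
On $\{\iota=0\}$, for $2\le p\le k$, we have $M_p=dF_p/d\tau+\tl M_p$. Here $F_p$ and $\tl M_p$ are $e^{\ii p\theta}$ times functions on $\mathcal N$ of $C^1$ norm at most $C^k$, and $\tl M_p=0$ over $\gamma$. Along the solution over $\gamma_h$ that has $\theta=\theta_0$ at a fixed point of $\gamma_h$,
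\[
\int_\R\tl M_p\,d\tau=\Pi_pe^{\ii p\theta_0},\qquad5^{-k}\sigma^4\le|\Pi_p|\le C^k\sigma^4.
\]
\end{lemma}
\begin{proof}
With $\kappa_p=4^{-p}(3^p+3(-1)^p)$, the binomial theorem and \eqref{eq:abY} give
\begin{align*}
M_p&=Y^p\Big(\kappa_p+\sigma^2\binom p2\big(-\tfrac14\big)^{p-2}\mathcal Q+O(C^p\sigma^3)\Big),\\
\frac d{d\tau}\frac{Y^{p+1}\bar Y}{4\ii p}&=Y^p\Big(1+\frac{\sigma^2}{3p}\big((p+1)\bar{\mathcal Q}-\mathcal Q\big)+O(\sigma^3)\Big).
\end{align*}
Define the real-linear map
\[
\Lambda_p(w)=\binom p2\big(-\tfrac14\big)^{p-2}w-\frac{\kappa_p}{3p}\big((p+1)\bar w-w\big).
\]
Since $\theta'=O(\sigma^2)$, we may also add the $\tau$-derivative of $\sigma^4e^{\ii p\theta}\Lambda_p(\frac\ii3\mathcal Q)$. We find that $M_p$ equals a $\tau$-derivative plus $\sigma^2e^{\ii p\theta}n_p(x)$, where
\begin{equation}\label{eq:np}
n_p=\Lambda_p\big(\mathcal Q+\tfrac\ii3\mathcal Q'\big)+O(C^p\sigma)\quad\text{in }C^1(\mathcal N).
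\end{equation}
In particular, the restriction of $n_p$ to $\gamma$ is $O(C^p\sigma)$ in $C^1$.

Let $g$ be the periodic solution of $g'+\ii p\theta'g=n_p$ on $\gamma$. Then $g=O(C^p/\sigma)$, and hence $g',g''=O(C^p\sigma)$. Extend $g$ to $\mathcal N$ as a constant plus a function of $C^2$ norm $O(C^p\sigma)$. Subtracting the $\tau$-derivative of $\sigma^4e^{\ii p\theta}g$ makes $n_p$ vanish on $\gamma$ and preserves \eqref{eq:np}. This defines $F_p$ and $\tl M_p=\sigma^2e^{\ii p\theta}n_p$.

Parametrize $\gamma_h$ by $\phi$. The orbit approaches $\gamma$ exponentially, uniformly in $\sigma$. So for $\theta_0=0$ the integrand $e^{\ii p\theta}n_p\,ds/d\phi$ differs from its unperturbed value by at most $C^p\min(\sigma,e^{-|\phi|/C})$. Therefore
\[
\sigma^{-4}\Pi_p=q\Lambda_p(1)+O(C^p\sigma\ln(1/\sigma)).
\]
Finally, $4^p\Lambda_p(1)=(-1)^p(8p(p-1)-1)-3^{p-1}$. This integer is negative for odd $p$ and congruent to $4$ modulo $8$ for even $p$. Hence $|\Lambda_p(1)|\ge4^{-p}$, and the error is negligible because $\sigma=k^{-k}$.
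\end{proof}

\subsection{Steering}
The next proposition applies to any small perturbation of the cluster, including a coupling to arbitrarily many slow variables $y$.

\begin{prop}\label{prop:steer}
There is $B=\sigma^{-C}$ with the following property. Consider a vector field in $(x,\theta,y)\in\mathcal N\times(\R/2\pi\mathbb Z)\times\R^m$, with time $\tau$, that is within $1/B$ in $C^1$ of the field of the cluster on $\{\iota=0\}$ with $y$ frozen. Let $\mathsf M(x,\theta,y)\in V$ be within $1/B$ of $(M_2,\dots,M_k)$ in $C^1$. Let $y_0(x,\theta)$ have derivative at most $1/B$, and let $T\ge1$.

Suppose that a control $u$ with $|u|\le1/B$ is prescribed successively on the intervals $[iT,(i+1)T)$. Then there are nonempty compact sets $\mathcal A_0\supset\mathcal A_1\supset\cdots$ of initial data on the graph of $y_0$, with $\mathcal A_i$ depending only on $u|_{[0,iT)}$, such that for $0\le\tau\le iT$:
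\begin{enumerate}[(i)]
\item every solution starting in $\mathcal A_i$ exists at time $\tau$ and satisfies $|\int_0^\tau(\mathsf M-u)|\le B$;
\item any two such solutions are within $B2^{\tau-iT}$ of each other at time $\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
We first build a horseshoe as in \cite{Mo}, keeping track of the powers of $\sigma$.

\emph{Step 1: two moves.} On a section through $\gamma$ choose coordinates $(\alpha,\beta)\in[-2,2]^2$, uniformly smooth in $\sigma$, whose axes are the local unstable and stable manifolds. If the section is small, the return map is $\mathsf L(\alpha,\beta)=(\alpha\lambda_+,\beta\lambda_-)$, where the functions $\lambda_\pm$ satisfy $\lambda_+\ge10$, $|\lambda_-|\le1/10$ and $|\nabla\lambda_\pm|\le1/100$.

Along $m$ iterates that stay in the square, $|\alpha_j|\le2\cdot10^{j-m}$ and $|\beta_j|\le2\cdot10^{-j}$. Let $\varsigma_j=|d\beta_j/d\alpha_j|$ be the slope of a tangent vector. If $2(\varsigma_0+1)\le10^m$, induction gives
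\begin{equation}\label{eq:incl}
|d\alpha_{j+1}|\ge8|d\alpha_j|,\qquad\varsigma_j\le10^{-j}(\varsigma_0+1).
\end{equation}
Let $\mathsf G$ be the transition map along $\gamma_h$, from a neighborhood of a point $(\alpha_h,0)$ to a neighborhood of a point $(0,\beta_h)$. Its first component satisfies $|\partial_\alpha\mathsf G_1(\alpha_h,0)|\ge\sigma^2/C$.

Put $\delta=\sigma^{20}$ and treat the elapsed time $s$ as one more variable. An \emph{arc} is a $C^1$ graph over $|\alpha|\le\delta$ in the section, with $|\beta|\le\delta$, $|d\beta/d\alpha|\le1$ and $|d(\theta,s,y)/d\alpha|\le C_1$. Let $m$ be the least integer with $10^{-m}\le\sigma^{30}$. The two \emph{moves} are the turn $\mathsf L$ and the excursion $\mathsf L^m\mathsf G\mathsf L^m$.

Consider the excursion in the unperturbed system. By \eqref{eq:incl}, $\mathsf L^m$ maps part of an arc onto a graph over $[-2,2]$ within $2\sigma^{30}$ of the axis in $C^1$. The map $\mathsf G$ sends the part $|\alpha-\alpha_h|\le\delta$ of this graph to a curve of slope at most $C\sigma^{-2}$ that crosses the strip $|\alpha|\le\sigma^{23}$. Then $\mathsf L^m$ maps part of that curve onto a graph over $|\alpha|\le2\delta$, within $\sigma^{27}$ of the axis in $C^1$. A turn also maps part of an arc onto a graph over $|\alpha|\le2\delta$, with $|\beta|\le\delta/2$ and slope at most $1/2$.

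In both moves $\alpha$ is expanded by at least $8$, and the norms of the intermediate tangent vectors sum to at most $C$ times the final $|d\alpha|$. So the new slope of $(\theta,s,y)$ is at most $C_1/8+C\le C_1/2$, for a suitable absolute $C_1$. The orbits involved stay within $C\delta$ of $\gamma$ or of $\gamma_h$.

Each move takes a time $O(\ln(1/\sigma))$ in $s$. The perturbation therefore changes it by at most $\sigma^{-C}/B$ in $C^1$. If $B$ is a large enough power of $1/\sigma$, we conclude that in the perturbed system each move maps a part of any arc onto an arc, and expands $\alpha$ by at least $2$.

\emph{Step 2: contraction.} Start from the arc $\beta=\theta=s=0$, $y=y_0$. Any finite sequence of moves selects a compact part of it. For two solutions from this part, the values of $(\alpha,\beta,\theta,s,y)$ at $j$ moves before the end differ by at most $C2^{-j}$. A move lasts less than $1$ in $\tau$ and has Lipschitz constant at most $\sigma^{-C}$. This proves (ii), provided we perform moves until the elapsed time is at least $iT$ at every point of the current arc.

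\emph{Step 3: feedback.} Put $\Pi(\theta)=(\Pi_pe^{\ii p\theta})_p$. For a unit vector $e\in V$, the real trigonometric polynomial $\langle e,\Pi(\theta)\rangle$ has mean zero. Its minimum is at most minus half the mean of its modulus, and hence at most $-\frac14\max_p|e_p\Pi_p|\le-6^{-k}\sigma^4$.

Along a solution let $\mathsf E(\tau)=\int_0^\tau(\mathsf M-u)-F(\tau)$, where $F=(F_p)_p$. We proceed in rounds. A new round starts if some point of the current arc has elapsed time less than $iT$. Let $\hat{\mathsf E}$ be the value of $\mathsf E$ at that point, and let $\theta_*$ minimize $\langle\hat{\mathsf E},\Pi(\cdot)\rangle$. Perform turns until $\theta$ is within $C\sigma^2$ of $\theta_*$ on the arc, and then perform one excursion. This takes at most $C\sigma^{-2}$ turns and a time at most $C$ in $\tau$.

By Lemma \ref{lem:pulse}, during the round $\mathsf E$ changes by $\Pi(\theta_*)+O(C^k\sigma^5)$ along every surviving solution. This holds however $u$ is later continued. By Step 2, the values of $\mathsf E$ at the start of the round are within $\sigma^{-C}$ of $\hat{\mathsf E}$. So the round decreases $|\mathsf E|$ whenever $|\mathsf E|$ exceeds a fixed power of $1/\sigma$. This proves (i).
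\end{proof}

\section{Shadowing}\label{sec:sh}

\subsection{Setup}
Let $n=N-4$. Write the $N$ vortices as $z_1,\dots,z_n$ and $z_0+\rho\xi_l$, $1\le l\le4$, where $\sum\xi_l=0$. The \emph{reduced system} consists of $z_0,\dots,z_n$, with circulations $a_0=4$ and $a_j=1$ for $j\ge1$. Its center is $0$, so it is described by $Z=(w_1,\dots,w_n)\in\C^n$, where $w_j=z_j-z_0$. Set
\[
H=-\sum_{j<l}a_ja_l\ln|z_j-z_l|,\qquad I=\sum_ja_j|z_j|^2,\qquad S_p=\sum_{j\ge1}w_j^{-p}.
\]
For a real function $K$, let $X_K$ be the Hamiltonian vector field $\dot{\bar w}_j=2\ii(\partial_jK+\frac14\sum_l\partial_lK)$, where $\partial_j=\partial/\partial w_j$. Extend $K\mapsto X_K$ complex-linearly. These fields are divergence free and satisfy $[X_K,X_{K'}]=X_{X_KK'}$. The field $X_I$ generates rotations.

The interaction of the cluster with the other vortices, beyond its monopole, is
\[
W=-\sum_{j,l}\ln\Big|1-\frac{\rho\xi_l}{w_j}\Big|=\re\sum_{p\ge2}\frac{\rho^p}pM_pS_p.
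\]
In the time $\tau=t/\rho^2$, the variable $\xi$ obeys the equation of an isolated cluster plus a term linear in $\nabla_\xi W$, and
\begin{equation}\label{eq:Z}
\frac{dZ}{d\tau}=\rho^2X_{H+W}.
\end{equation}
Put $I_*=N-\frac34\rho^2$ and $E_*=N^2E-6\ln(1/\rho)-H_4^*$. Note that $E_*/N^2\to E$. The surface $\Sigma_{N,E}$ is given by
\begin{equation}\label{eq:cons}
\iota_1=\rho^{-2}(I_*-I(Z)),\qquad\iota_2=E_*-H(Z)-W.
\end{equation}

Let $\mathcal D$ be the set where $I<N+2$ and all distances $|z_j-z_l|$ exceed $d/8$. Its volume is $\tl O(1)$. Take $\ell$ and $g_*$ from Lemma \ref{lem:int} and $B$ from Proposition \ref{prop:steer}. Represent the letters by vector fields:
\[
\pi(e_0)=L\rho^2X_H,\qquad\pi(u)=\frac{L\rho^2}{B}\sum_{p=2}^k\frac{\rho^p}pX_{\re(u_pS_p)}.
\]
Extend $\pi$ to words of length at most $k$ by composing differential operators. It sends $\g$ to Hamiltonian fields. For $g\in G$, let $\Phi_g$ be the time-one map of $\pi(\log g)$, and put $\Psi=\Phi_{g_*}$.

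We cut time into \emph{blocks} $[iT,(i+1)T]$ in $\tau$, where $T=L\ell$. A block lasts $h=T\rho^2$ in $t$. Its signature is that of the control $s\mapsto B(M_2,\dots,M_k)(iT+Ls)$, $0\le s\le\ell$.

\begin{lemma}\label{lem:CF}
The following hold on $\mathcal D$, for elements of $G$ whose logarithms are moderate.
\begin{enumerate}[(i)]
\item $\Phi_g$ moves points by at most $d\rho^{0.4}$, satisfies $|D\Phi_g-1|\le\rho^{0.4}$, and $\Phi_{gg'}=\Phi_{g'}\circ\Phi_g+O(\rho^{k/5})$.
\item Over a block with signature $g$ on which $|\xi|\le1$, the solution map of \eqref{eq:Z} is $\Phi_g+O(\rho^{k/5})$.
\item $\Psi$ is the time-$h$ map of a rotation-invariant Hamiltonian $\tl H$, with $\tl H-H\la\rho^{1.32}$ and $\nabla(\tl H-H)\la\rho^{0.54}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Treat $w$ and $\bar w$ as independent complex variables, and work in the polydisc of radius $d/100$ about a point of $\mathcal D$. There $\pi(e_0)\la d(\rho/d)^2=d\rho^{0.44}$, and the control letters are $\tl O(d(\rho/d)^4)$. By Cauchy's estimates, each further letter in a word contributes a factor $\tl O(\rho^{0.44})$. This gives the first two claims in (i).

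Now multiply every letter by a complex parameter $\lambda$, and drop the terms $p>k$ from $W$. All maps in (i) and (ii) are then analytic in $|\lambda|\le\rho^{-0.4}$, with values in the polydisc. To order $k$, the Taylor series of $F\circ\Phi_g$ in $\lambda$ is $\pi(g)F$. Iterating the fundamental theorem of calculus shows that the same holds for the solution map of a block with signature $g$. So the maps being compared agree to order $k$ at $\lambda=0$, and they differ by $O(\rho^{0.4k})$ at $\lambda=1$. The terms $p>k$ contribute $\tl O((\rho/d)^k)=O(\rho^{k/5})$.

Rotations fix no nonzero element of $V$. Since $g_*$ is invariant, every term of $\log g_*-\ell e_0$ therefore contains at least two control letters. Its Hamiltonian is rotation invariant and of size $\tl O(d^2(\rho/d)^8)$. Divide by $h\ge\rho^2$ and apply Cauchy's estimate to obtain (iii).
\end{proof}

\subsection{The Good Set}
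Outside a very small set, the controls can move $Z$ in every direction.

\begin{lemma}\label{lem:rank}
There is an open set $\mathcal R\subset\mathcal D$ with $|\mathcal D\setminus\mathcal R|\le\rho^{40}$ such that, at each $Z\in\mathcal R$, every $e\in\C^n$ equals $\pi(v)(Z)$ for some $v\in\g_0$ with $|v|\le\rho^{-k/100}|e|$.
\end{lemma}
\begin{proof}
Let $\nu=\lceil\sqrt{2N}\rceil$ and $u_j=1/w_j$. Counting dimensions, we find a real polynomial $Q_j$ on the plane, of degree at most $\nu$, that vanishes at $u_l$ for all $l\ne j$. We choose it independently of $u_j$ and normalize it to have supremum $1$ on $B(0,8/d)$. The Remez inequality \cite{BrG} says that a real polynomial of degree $\nu$ with supremum $1$ on a disc has modulus at most $\ep$ on at most a fraction $8\ep^{1/\nu}$ of that disc. By Fubini's theorem, outside a set of volume $\tl O(d^{-2}\rho^{50})$ there are such polynomials with $|Q_j(u_j)|>\rho^{50\nu}$ for all $j$. The set where they exist is semialgebraic, and we let $\mathcal R$ be its interior.

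We have
\[
X_{S_p}\bar S_q=2\ii pq\Big(\sum_lu_l^{p+1}\bar u_l^{q+1}+\tfrac14S_{p+1}\bar S_{q+1}\Big).
\]
Let $\Theta$ be a monomial in $u,\bar u$ that is divisible by $|u|^6$ and has degree $O(\nu)$. By this identity, the Hamiltonian vector of $\sum_l\Theta(u_l)$ at $Z$ is a combination of the control letters and their first brackets, with coefficients at most $\rho^{-C\nu}$.

For $Z\in\mathcal R$ and $\beta\in\C$, apply this to the polynomial $\Theta(u)=|u|^6Q_j(u)^2\re(\beta(u-u_j))$, with coefficients frozen at $Z$. The differential of $\sum_l\Theta(u_l)$ at $Z$ is $|u_j|^6Q_j(u_j)^2\re(\beta\,du_j)$. So every unit vector is obtained with coefficients at most $\rho^{-C\nu}\le\rho^{-k/100}$.
\end{proof}

Next we define a cutoff that excludes close approaches. Let $\beta$ be smooth, positive exactly on $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\psi$ be smooth, zero on $(-\infty,1]$ and equal to $1$ on $[2,\infty)$. Both take values in $[0,1]$.

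For a triple $\mathsf t\subset\{0,\dots,n\}$, let $I_{\mathsf t}$ be its moment of inertia about its own center. For a pair $j,l$, let $H^{jl}$ be the energy of the system in which $z_j$ and $z_l$ are merged at their center. Define a corrected distance by
\[
-a_ja_l\ln\tl d_{jl}=\tl H-H^{jl}.
\]
On the part of $\mathcal D$ where all $I_{\mathsf t}>d_3^2/2$, we have $\tl d_{jl}=(1+o(1))|z_j-z_l|$ whenever $|z_j-z_l|\le5d$. There we set
\[
\chi=\beta_I\cdot\beta\big(e^N(\tl H-E_*)\big)\prod_{\mathsf t}\psi(I_{\mathsf t}/d_3^2)\prod_{|z_j-z_l|<4d}\psi(\tl d_{jl}/d),\qquad\beta_I=\beta\big(e^N\rho^{-2}(I-I_*)\big).
\]
Extended by zero, $\chi$ is smooth. All distances exceed $d/2$ on its support. The \emph{good set} is $\mathcal G=\{\chi>0\}\cap\mathcal R$.

\begin{mydef}
A \emph{chain} is a finite sequence $Z_0,Z_1,\dots$ in $\mathcal G$ such that $Z_{i+1}=\Phi_{\exp v_i}(\Psi Z_i)$, where each $v_i\in V$ has only a $p=2$ component and $|v_i|\le1/L$.
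\end{mydef}

\subsection{Chains Are Shadowed}

\begin{prop}\label{prop:shadow}
For every chain there is a solution of the $N$-vortex system on $\Sigma_{N,E}$ such that, at each time $t=ih$ of the chain, $|\xi|\le1$ and $|Z-Z_i|\le\rho$.
\end{prop}
\begin{proof}
\emph{Step 1: a modified system.} Take the slow variables $y=(e^{N/2}\iota,Z/d)$. In the right-hand sides of the equations and in the $M_p$, replace $e^{N/2}\iota$ by a fixed bounded smooth function of it that is the identity on the unit disc. Multiply all terms involving $Z$ by a cutoff, varying on the scale $d/N^C$, that is supported in $\mathcal D$ and equals $1$ where $I\le N+1$ and all distances exceed $d/4$.

The resulting system is within $\sigma^{-C}e^{-N/2}+\rho^{0.4}\le1/B$ of the unperturbed one in $C^1$. Define $y_0$ by $Z=Z_0$ and \eqref{eq:cons}. Proposition \ref{prop:steer} applies.

\emph{Step 2: the corrected state.} We shall choose $v_i'\in\g_0$ and the control on each block inductively. Put $b_i=g_*\exp(v_i)\exp(v_i')$. For a solution with block signatures $s_0,s_1,\dots$, define
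\[
r_0=1,\qquad r_{j+1}=b_j^{-1}r_js_j\in\exp\g_0,\qquad\tl Z_j=\Phi_{r_j^{-1}}(Z(jT)).
\]
Let $\Delta=\rho^{k/10}$. The inductive hypothesis is that, for all solutions from $\mathcal A_i$ and all $j\le i$,
\begin{equation}\label{eq:ind}
|r_j-1|\le L^{-1/2},\qquad|\tl Z_j-Z_j|\le\Delta,\qquad|Z(jT)-Z_j|\le\rho.
\end{equation}
It holds for $i=0$. Since $r_js_jr_{j+1}^{-1}=b_j$, Lemma \ref{lem:CF} gives
\begin{equation}\label{eq:rec}
\tl Z_{j+1}=\Phi_{\exp v_j'}\Phi_{\exp v_j}\Psi(\tl Z_j)+O(\rho^{k/5}).
\end{equation}

\emph{Step 3: oscillation over $\mathcal A_i$.} By Proposition \ref{prop:steer}(ii) and \eqref{eq:sig}, for $j<i$ the oscillation of $s_j$ over $\mathcal A_i$ is at most a moderate multiple of $L^{-1}2^{-T(i-j-1)}$. The recursion for $r_j$ has a moderate Lipschitz constant, which is far smaller than $2^T$. So the oscillation of $r_j$ is at most a moderate multiple of $L^{-1}2^{-T(i-j)}$.

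It follows that for $j=\max(0,i-N^3)$ the oscillation of $\tl Z_j$ is at most $\rho^k$. Applying \eqref{eq:rec} at most $N^3$ times, we see that the oscillation of $\tl Z_i$ is at most $\rho^{k/6}$.

\emph{Step 4: the next control.} Let $\hat r$ and $\hat Z$ be the values of $r_i$ and $\tl Z_i$ at one point of $\mathcal A_i$. By Lemma \ref{lem:rank}, choose $v_i'$ with
\[
\pi(v_i')(Z_{i+1})=Z_{i+1}-\Phi_{\exp v_i}\Psi(\hat Z),\qquad|v_i'|\le2\rho^{-k/100}\Delta.
\]
The element $\hat r^{-1}b_i$ has $e_0$-coefficient $\ell$ and lies within $\delta_*$ of $g_*$. By Lemma \ref{lem:int} it is the signature of a control $\tl u$ with $|\tl u|\le1$. Prescribe $u(iT+Ls)=\tl u(s)/B$.

On $\mathcal A_{i+1}$, Proposition \ref{prop:steer}(i) and \eqref{eq:sig} show that $|s_i-\hat r^{-1}b_i|$ is a moderate multiple of $1/L$. By Step 3, so is $|r_{i+1}-1|$. This gives the first bound in \eqref{eq:ind}. By \eqref{eq:rec} and Step 3,
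\[
|\tl Z_{i+1}-Z_{i+1}|\le C\rho^{k/6}+C|v_i'|(|v_i'|+\Delta)\le\Delta.
\]
Every term of $\log r_{i+1}$ contains a control letter, so $Z((i+1)T)-\tl Z_{i+1}\la\rho^4/d^3=\rho^{1.66}$. This closes the induction.

\emph{Step 5: the modifications are inactive.} By \eqref{eq:ind}, the cutoff in $Z$ always equals $1$. The Hamiltonians of $\pi(\log r_j)$ and $\rho^2X_W$ are $\tl O(\rho^4/d^2)$. So are their derivatives along rotations, because rotations act on the letters with weights at most $k$ and on $S_p$ with weight $p$. Hence throughout block $j$,
\[
I(Z)-I(Z_j)\la\rho^{2.44},\qquad|H(Z)-H(Z_j)|+|W|\la\rho^{0.44}.
\]
As long as $|\iota|\le e^{-N/2}$, the solution is a true one and \eqref{eq:cons} holds. Since $Z_j\in\mathcal G$, this gives $|\iota|\le3e^{-N}$. By continuity, the solution is a true one throughout the chain.
\end{proof}

\section{Key Proposition}\label{sec:key}

It remains to find chains that travel far. Put $J=1/|S_2|$. Let $\mathcal T$ be the set where all distances $|z_j-z_l|$ exceed $e^{-N}$, and where $|S_2|>1$, $I<N+\frac12$ and $|H-E_*|<e^{-N}/8$. Let $\mathcal T'\supset\mathcal T$ be defined in the same way with the thresholds $e^{-N}/2$, $1/2$, $N+1$ and $e^{-N}/4$. Near $\mathcal T'$ we have $\chi=\beta_I$.

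\begin{prop}\label{prop:key}
For every open $A\subset\mathcal G$ there is an open set $R\supset A$ with the following properties. Each point of $R$ is the end of a chain that starts in $A$ and has at most $\rho^{-7}$ steps. For $K\in\{H,J\}$ and all $\varphi\in C_c^2(\mathcal T)$,
\begin{equation}\label{eq:key}
\int_R\beta_I\,X_K\varphi\,dZ\la\rho^{2.08}\|\varphi\|_{C^2}.
\end{equation}
\end{prop}

The trivial bound is $\tl O(\rho^2)$, which is the volume of the support of $\beta_I$. So \eqref{eq:key} says that $R$ is almost invariant under both flows.

\subsection{Step 1: Flux into the Bad Set}

\begin{lemma}\label{lem:flux}
We have $\int|X_{\tl H}\chi|\,dZ\la\rho^{4.08}$.
\end{lemma}
\begin{proof}
The first two factors of $\chi$ are conserved by $X_{\tl H}$. The support of $\beta_I$ is a thin shell around an ellipsoid. Under Lebesgue measure on this shell, any three or fewer linearly independent differences of positions or of centers have a joint density that is $\tl O(\rho^2)$ and is supported in a ball of radius $N^C$. We omit the factor $\rho^2$ in the rest of the proof.

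\emph{Triples.} The internal interactions of a triple conserve $I_{\mathsf t}$. Hence
\[
|X_HI_{\mathsf t}|\le C\sum_{j,l\in\mathsf t}\sum_{m\notin\mathsf t}\frac{|z_j-z_l|^2}{|z_j-z_m||z_l-z_m|}.
\]
The set $\{I_{\mathsf t}\le2d_3^2\}$ has volume $O(d_3^4)$ in the two internal differences, and integration in $z_m$ costs a logarithm. With Lemma \ref{lem:CF}(iii), the triples contribute
\[
\tl O(d_3^4+d_3^3\rho^{0.54})=\tl O(\rho^{2.08}+\rho^{2.1}).
\]

\emph{Pairs.} Since $X_{\tl H}\tl H=0$, we have $|X_{\tl H}\psi(\tl d_{jl}/d)|\le C|X_{\tl H}H^{jl}|$. Write
\[
H=H^{jl}-a_ja_l\ln|z_j-z_l|+U.
\]
The flows of the first two terms conserve $H^{jl}$. Let $c$ be the center of the pair. On the support of $\chi$, every other vortex satisfies $|z_m-c|\ge d_3/C$. The dipole term of $U$ vanishes, so the gradient of $U$ in the variables of the merged system is $O(d^2\sum_m|z_m-c|^{-3})$. Thus
\[
X_{\tl H}H^{jl}\la\Big(d^2\sum_m|z_m-c|^{-3}+\rho^{0.54}\Big)\sum\frac1{\mathrm{dist}},
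\]
where the last sum runs over the mutual distances of the merged system. Integrate over $|z_j-z_l|\le4d$. The worst term is $|z_m-c|^{-4}$, and the pairs contribute
\[
\tl O(d^4d_3^{-2}+d^2\rho^{0.54})=\tl O(\rho^{2.08}+\rho^{2.1}).\qedhere
\]
\end{proof}

Since $\Psi$ preserves volume and $h\la\rho^2$, it follows that
\begin{equation}\label{eq:leak}
\int|\chi\circ\Psi^{\pm1}-\chi|\,dZ\la\rho^{6.08}.
\end{equation}

\subsection{Step 2: Invariance under the Free Motion}
Let $R^j$ be the set of ends of chains that start in $A$ and have at most $j$ steps. These sets are open, increasing and contained in $\mathcal D$. So there is $j\le\rho^{-7}$ with $|R^{j+1}\setminus R^j|\la\rho^7$. Set $R=R^j$ and $f=1_R$.

We have $f(\Psi Z)\ge f(Z)$ unless $\chi(\Psi Z)=0$, or $\Psi Z\notin\mathcal R$, or $\Psi Z\in R^{j+1}\setminus R$. By \eqref{eq:leak} and Lemma \ref{lem:rank}, the integral of $\chi$ over these exceptions is $\tl O(\rho^{6.08})$. On the other hand,
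\[
\int\chi\,(f\circ\Psi-f)=\int f\,(\chi\circ\Psi^{-1}-\chi)\la\rho^{6.08}.
\]
Combining the two facts, and using \eqref{eq:leak} once more for $\Psi^{-1}$, we obtain
\begin{equation}\label{eq:inv}
\int\chi\,|f\circ\Psi^{\pm1}-f|\,dZ\la\rho^{6.08}.
\end{equation}
Now $\Psi$ preserves $\beta_I$, and $\varphi\circ\Psi^{-1}=\varphi-hX_H\varphi+\tl O(\rho^{2.54}\|\varphi\|_{C^2})$. Integrate this against $f\beta_I$, use \eqref{eq:inv}, and divide by $h\ge\rho^2$. This proves \eqref{eq:key} for $K=H$.

\subsection{Step 3: Invariance under the Quadrupole Control}
We have $dJ=-|S_2|^{-3}\re(\bar S_2\,dS_2)$. On $\mathcal T'$, let $v_\pm(Z)\in V$ have the single component $\mp\bar S_2/(8L|S_2|^3)$, which is allowed in a chain. Define $\Theta_\pm(Z)=\Phi_{\exp v_\pm(Z)}(Z)$. With $\eta=\rho^4/(16B)$,
\[
\Theta_\pm=\mathrm{id}\pm\eta X_J+\tl O(\rho^8)\quad\text{in }C^1(\mathcal T').
\]
The field $X_J$ is divergence free and conserves $I$. So the Jacobian of $\Theta_\pm$ is $1+\tl O(\rho^8)$, and $\beta_I\circ\Theta_\pm-\beta_I\la\rho^6$. A change of variables gives, for $\varphi\in C_c^2(\mathcal T')$,
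\begin{equation}\label{eq:Th}
\int\beta_I\varphi\,(f\circ\Theta_\pm-f)=\mp\eta\int f\beta_IX_J\varphi+\tl O(\rho^8\|\varphi\|_{C^2}).
\end{equation}

By the definition of a chain, $f(\Theta_\pm Z)\ge f(\Psi^{-1}Z)$ unless $\beta_I(\Theta_\pm Z)=0$, or $\Theta_\pm Z\notin\mathcal R$, or $\Theta_\pm Z\in R^{j+1}\setminus R$. The integral of $\beta_I$ over these exceptions is $\tl O(\rho^7)$. If $\varphi\ge0$, then \eqref{eq:inv} shows that the left side of \eqref{eq:Th} is at least $-\tl O(\rho^{6.08}\|\varphi\|_\infty)$, for both signs. Dividing by $\eta$ proves \eqref{eq:key} for $K=J$ and such $\varphi$.

For a general $\varphi\in C_c^2(\mathcal T)$, take $0\le\varphi_*\in C_c^2(\mathcal T')$ with $\varphi_*=1$ on $\mathcal T$ and $\|\varphi_*\|_{C^2}\la1$. Apply the result to $\varphi_*$ and to $\varphi+\|\varphi\|_\infty\varphi_*$. This completes the proof of Proposition \ref{prop:key}.\qed

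\section{Proof of Main Results}\label{sec:MR}
In this section constants may depend on the data of Theorem \ref{thm:main} and on the fixed parameters introduced below, but never on $N$.

\subsection{Multipole Fields}
Call a vector field \emph{admissible} if it has the form
\[
Y=\alpha X_J+\sum_{m=0}^{m_0}\alpha_m\ad_{X_J}^mX_H,
\]
where $m_0$ is independent of $N$ and each derivative of the real coefficients $\alpha,\alpha_m$ is bounded by a power of $N$. Such fields conserve $I$. Since the brackets are divergence free, $\dv(\varphi Y)$ is a sum of terms $X_K\varphi'$ with $K\in\{H,J\}$, where $\varphi'$ involves at most $m_0$ derivatives of $\varphi$. Proposition \ref{prop:key} therefore gives
\begin{equation}\label{eq:adm}
\int_R\beta_I\dv(\varphi Y)\,dZ\la\rho^{2.08}\|\varphi\|_{C^{m_0+2}}
\end{equation}
for $\varphi$ compactly supported in $\mathcal T$ and in the domain of $Y$.

To produce useful admissible fields, we place $z_1$ close to $z_0$. Put
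\[
w=z_1-z_0,\qquad c=\tfrac15(4z_0+z_1),\qquad y_j=z_j-c\quad(2\le j\le n),\qquad T_p=\sum_{j\ge2}y_j^{-p}.
\]
Let $\mathcal U$ be the region where $N^{-A}<|w|<2N^{-A}$, $1/N<|y_j|<N$ and $|y_j-y_l|>1/N$.

\begin{lemma}\label{lem:multi}
For every $P$ there is $A$ such that the following holds. To each $\f(y)=\sum_{p=2}^Pq_py^{-p-1}$ one can associate an admissible field $Y[\f]$ on $\mathcal U$, real-linear in $q$, that conserves $\arg w$ and along which
\[
\dot{\bar z}_j=\f(y_j)+O(|q|N^{-10}),\qquad2\le j\le n.
\]
The first derivatives of the error in the variables $y_l$ obey the same bound.
\end{lemma}
\begin{proof}
In these coordinates $X_K$ is given by $\dot{\bar w}=\frac52\ii\,\partial_wK$ and $\dot{\bar z}_j=2\ii\,\partial_{y_j}K$. We have $J=|w|^2/|U|$, where $U=w^2S_2=1+w^2\sum_j(y_j+w/5)^{-2}$. The logarithms of $|w|$ cancel in
\[
F=-H-2\ln J=F_0(y)+g+\bar g,\qquad g=\log U+\frac12\sum_j\Big(4\log\Big(1+\frac w{5y_j}\Big)+\log\Big(1-\frac{4w}{5y_j}\Big)\Big).
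\]
So $J$ and $F$ are analytic in $(w,\bar w)$ for $|w|\le N^{-2}$. They and their derivatives are bounded there by powers of $N$ that do not depend on $A$.

We have $g=O(w^2)$. The coefficient of $w^p$ in $g$ is $b_pT_p$ plus a polynomial in $T_2,\dots,T_{p-2}$, where
\[
2p\,5^pb_p=(-1)^p(50p(p-1)-4)-4^p.
\]
This number is positive for $p=2,4$ and negative for all other $p\ge2$.

Let $\mathsf D=\frac{2\ii}5X_J$. On power series in $(w,\bar w)$ with coefficients depending on $y$, it equals $\mathsf D_0=w\partial_w-\bar w\partial_{\bar w}$ plus terms that raise the degree. Modulo terms of degree greater than $P$, it is therefore annihilated by $\prod_{|l|\le P}(\mathsf D-l)^{P+1}$. Let $\mathsf q_p$ be the polynomial for which $\mathsf q_p(\mathsf D)$ is the projection onto the generalized eigenspace of the eigenvalue $p$. The lowest-order term of $G_p=\mathsf q_p(\mathsf D)F$ is an eigenvector of $\mathsf D_0$ with eigenvalue $p$. Hence
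\[
G_p=g_p(y)w^p+O(N^C|w|^{p+1}),\qquad2\le p\le P.
\]
To find $g_p$, treat $w$ and $\bar w$ as independent and restrict to $\bar w=0$. This set is invariant, and on it $\mathsf D=wU^{-1/2}\partial_w$ and $F=F_0+g$. Since $U=1+O(w^2)$ and $g=O(w^2)$, we find that $g_p$ is $b_pT_p$ plus a polynomial in $T_2,\dots,T_{p-2}$.

For $\alpha\in\C$, the field $\re(\alpha w^{-p}X_{G_p})$ is admissible. Along it
\[
\dot{\bar z}_j=\ii\alpha\,\partial_{y_j}g_p+O(N^C|\alpha w|),\qquad\dot w=O(N^C|\alpha/w|).
\]
The relation between the $g_p$ and the $T_p$ is triangular with $b_p\ne0$. So a combination of these fields has $\dot{\bar z}_j=\f(y_j)+O(N^C|q||w|)$. Now subtract a multiple of $X_J$, of size $O(N^C|q||w|^{-2})$, to make $\arg w$ constant. Since $\partial_{y_j}J=O(N^C|w|^4)$, this does not affect the estimate. It remains to take $A$ large.
\end{proof}

\subsection{A Path of Discs}

\begin{lemma}\label{lem:discs}
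Let $E$, $\ep$ and $\mu_0,\dots,\mu_{n_*}$ be as in Theorem \ref{thm:main}. There are $m$, $r>0$ and a smooth path $x:[0,n_*]\to\C^m$ with the following properties. For each $s$, the closed discs $\bar B(x_a(s),3r)$ are disjoint. The uniform probability measure $\nu_s$ on $\bigcup_aB(x_a(s),r)$ has center $0$, second moment $1$ and energy $E$. The differential $\mathsf A_s:\C^m\to\R^4$ of these quantities with respect to $x$ is onto. Finally, $W_1(\nu_i,\mu_i)<\ep/2$ for $0\le i\le n_*$.
\end{lemma}
\begin{proof}
We may assume that each $\mu_i$ has a bounded, compactly supported density, center $0$, second moment $1$ and energy less than $E$. Indeed, mixing in a little of the Rankine vortex makes the energy less than $E$. Then we truncate, mollify, recenter and contract slightly. Finally we restore the second moment by mixing in a small multiple of the uniform measure on a large centered disc.

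Draw $m_1$ independent points from each $\mu_i$. Consider the hybrid configurations formed by the first $j$ points of sample $i+1$ and the last $m_1-j$ points of sample $i$. The centered fourth moments of their centers, second moments and discrete energies are $O(m_1^{-2})$. By a union bound and the convexity of $\En$, we can choose the samples so that, uniformly in $i$ and $j$, the center is $o(1)$, the second moment is $1+o(1)$ and the energy is at most $\max_i\En(\mu_i)+o(1)$. We can also require that all sample points are more than $m_1^{-2}$ apart.

Join consecutive hybrids by moving one point along a smooth path in a fixed disc, keeping a distance at least $m_1^{-2}/3$ from the other points. During such a move the three quantities change by $O(m_1^{-1}\ln m_1)$.

To adjust the energy, add a regular polygon with $m_2=\lceil m_1^{0.9}\rceil$ vertices and radius $e^{-\lambda}$, centered at a fixed point away from that disc. Put $m=m_1+m_2$ and $r=e^{-\sqrt m}$. Translate and dilate all points so that their center is $0$ and their second moment is $1-r^2/2$. For disjoint discs, the mean value property gives
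\[
\En(\nu_s)=-\frac1{m^2}\sum_{a<b}\ln|x_a-x_b|+\frac1{2m}\Big(\frac14-\ln r\Big).
\]
The right side is less than $E$ at $\lambda=\ln m$. For $\lambda\ge\ln m$, its derivative in $\lambda$ is $(\frac12+o(1))m^{-0.2}$. So it equals $E$ at a unique $\lambda(s)\le Cm^{0.2}$, which is smooth in $s$. For large $m$, all distances are then much larger than $r$. Varying $\lambda$ changes the energy and fixes the center and the second moment, so $\mathsf A_s$ is onto. The last claim follows from the law of large numbers.
\end{proof}

\subsection{Transport}
Fix this path and a point $c_*$ at distance at least $1$ from all the discs $\bar B(x_a(s),3r)$. Distribute the labels $2,\dots,n$ as evenly as possible among the discs, with label $j$ going to disc $a(j)$. Choose points $\eta_j\in B(0,r)$ that, within each group, are asymptotically uniformly distributed and at least $3c_0N^{-1/2}$ apart, where $c_0>0$ is fixed. Put $z_j^s=x_{a(j)}(s)+\eta_j$.

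Let $\delta>0$ be small. By Runge's theorem and a partition of unity in $s$, there are $P$ and functions $\f_{a,s}$ as in Lemma \ref{lem:multi}, smooth in $s$, such that
\[
|\f_{a,s}(z-c_*)-\delta_{ab}|\le\delta\qquad\text{for }z\in\bar B(x_b(s),3r).
\]
Take $A$ from that lemma. Let $\mathcal V_s\subset\mathcal U$ be the set where $|z_j-z_j^s|<r_0$, $|c-c_*|<1/N$ and $|z_j-z_l|>c_0N^{-1/2}$ for distinct $j,l\ge2$. Here $r_0<r$ is a small constant that depends only on the path.

Recall that $I_*/N\to1$, that $E_*/N^2\to E$ and that $\mathsf A_0$ is onto. Translating the groups by $o(1)$, we find a point $Z^0\in\mathcal V_0$ with
\[
c=c_*,\qquad w=\tfrac32N^{-A},\qquad z_j=z_j^0+o(1),\qquad I=I_*,\qquad H=E_*.
\]
Let $\mathcal B$ be the ball of radius $N^{-A-10}$ about $Z^0$.

\begin{lemma}\label{lem:transport}
If $\delta$ is small, there is an admissible field $Y_s$ on $\mathcal V_s$, smooth in $s$, whose flow is defined on $\mathcal B$ for $0\le s\le n_*$, conserves $H$, and satisfies $\max_j|z_j-z_j^s|\le C_2\delta+o(1)$. The constant $C_2$ depends only on the path. The derivatives of any fixed order of the flow, of its inverse and of their Jacobians are at most $e^{CN}$.
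\end{lemma}
\begin{proof}
For $\mathsf v\in\C^m$, consider the field $Y[\sum_a\bar{\mathsf v}_a\f_{a,s}]$. It moves group $a$ with velocity $\mathsf v_a+O(\delta|\mathsf v|)$. By Cauchy's estimate, it changes distances within a group at a relative rate $O(\delta|\mathsf v|)$. Let $\mathsf A_s(Z)\mathsf v$ be the derivative of
\[
\Big(N^{-1}\sum_{j\ge2}z_j,\ \ N^{-1}\sum_{j\ge2}|z_j|^2,\ \ N^{-2}H\Big)
\]
along the components $j\ge2$ of this field, with $z_0$ and $z_1$ held fixed. Then
\[
|\mathsf A_s(Z)-\mathsf A_s|\le C\big(\delta+\max_j|z_j-z_j^s|\big)+o(1),
\]
with $C$ depending only on the path. So $\mathsf A_s(Z)$ is onto if $r_0$ and $\delta$ are small.

Let $\mathsf v(s,Z)$ be the orthogonal projection of $x'(s)$ onto $\ker\mathsf A_s(Z)$, and let $Y_s$ be the corresponding field. It fixes $c=-\frac15\sum_{j\ge2}z_j$. It conserves $\arg w$, and it conserves $I=\frac45|w|^2+5|c|^2+\sum_{j\ge2}|z_j|^2$. Hence it also fixes $w$. Thus $z_0$ and $z_1$ are at rest, and $H$ is conserved. Since $\mathsf A_sx'(s)=0$, we have $|\mathsf v-x'(s)|\le C|\mathsf A_s(Z)-\mathsf A_s|$. Gronwall's inequality gives the bound on $z_j-z_j^s$ and shows that the flow stays in $\mathcal V_s$.

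Use $(w,z_2,\dots,z_n)$ as coordinates, with $w$ as a parameter. The functions $c$ and $\mathsf v$ have Lipschitz constants $O(N)$ for the $\ell^\infty$ norm. So $DY_s$ is a sum of three matrices. The first is block diagonal and bounded, and it is traceless because the $\f_{a,s}$ are holomorphic. The second has bounded rank and norm $O(N)$. The third has norm $O(N^{-8})$. Hence both $DY_s$ and $\dv Y_s$ are $O(N)$. All other derivatives of $Y_s$ are bounded by powers of $N$, and the last claim follows from Gronwall's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $\delta$ so small that Lemma \ref{lem:transport} applies and $C_2\delta<\ep/4$. Choose a smooth $\varphi_0$, with values in $[0,1]$, that is supported in $\mathcal B\cap\{|H-E_*|<e^{-N}/8\}$. We require that it equals $1$ on the set obtained by halving the radius and the threshold, and that its derivatives of each fixed order are at most $e^{CN}$.

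Near $Z^0$, the functions $I$ and $H$ are part of a coordinate system whose distortion is bounded by a power of $N$. To see this, vary $|w|$ and dilate the $y_j$. Therefore
\[
\mathfrak m=\int\beta_I\varphi_0\,dZ\ge e^{-CN\ln N}\rho^2.
\]
Let $\varphi_s$ solve $\partial_s\varphi_s+\dv(\varphi_sY_s)=0$. By Lemma \ref{lem:transport}, it is supported in $\mathcal T\cap\mathcal V_s$, and $\|\varphi_s\|_{C^{m_0+2}}\la1$.

Put $U_i=\{\varphi_i>0\}$ and $A_0=U_0\cap\mathcal G$. Since $\chi=\beta_I$ on $\mathcal T$, we have $\int_{A_0}\beta_I\varphi_0\ge\mathfrak m-\rho^{40}$. Given $A_i$, let $R_i\supset A_i$ be the set provided by Proposition \ref{prop:key}, and put $A_{i+1}=R_i\cap U_{i+1}$. Integrating \eqref{eq:adm} over $s\in[i,i+1]$ gives
\[
\int_{A_{i+1}}\beta_I\varphi_{i+1}=\int_{R_i}\beta_I\varphi_{i+1}\ge\int_{A_i}\beta_I\varphi_i-\tl O(\rho^{2.08}).
\]
The total loss is $o(\mathfrak m)$, so $A_{n_*}$ is not empty. Going backwards from a point of $A_{n_*}$, we obtain a chain with at most $n_*\rho^{-7}$ steps that starts in $U_0$ and visits $U_1,\dots,U_{n_*}$ in this order.

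Proposition \ref{prop:shadow} gives a solution on $\Sigma_{N,E}$ that follows this chain. At the visit to $U_i$, all but five vortices are within $C_2\delta+o(1)$ of the points $z_j^i$, and those five are near $c_*$. Hence $W_1(\omega_N,\nu_i)\le\ep/4+o(1)$, and \eqref{eq:visit} follows. In the time of \eqref{eq:PVM}, the chain lasts at most $2\pi Nn_*\rho^{-7}h\le\rho^{-6}=\exp(6N^{3/2})$.

For the second statement, let $\mu_1,\dots,\mu_{n_*}$ be an $\ep$-net of the compact set $\Sh_E$, and let $\ep$ tend to $0$ slowly as $N\to\infty$. Then every element of $\Sh_E$ is within $o(1)$ of the orbit. By Lemma \ref{lem:shell}, every point of the orbit is within $o(1)$ of $\Sh_E$.\qed

\subsection{Proof of Corollary \ref{cor:main}}
Let $\bar\omega$ be a bounded probability density with finite second moment. On $\Sigma_{N,E}$,
\[
\pi\,\mathfrak F_N(\zeta,\bar\omega)=E+\En(\bar\omega)+\int(\ln|\cdot|*\bar\omega)\,d\omega_N.
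\]
The function $\ln|\cdot|*\bar\omega$ is Lipschitz. So if $\omega_N\to\bar\omega$ in $W_1$, the right side tends to $E-\En(\bar\omega)$. Part (i) now follows from Theorem \ref{thm:main} with $\mu_0=\omega^0$, $\mu_1=\omega^1$ and $\ep\to0$ slowly.

For (ii), let $\mu_1$ be a mixture of the Rankine vortex with a small multiple of the uniform measure on the unit circle. By convexity, $\mu_1\in\Sh_E$. Since it has a singular part, it is at a positive distance from the closed set of probability densities bounded by $\|\omega^0\|_\infty$. That set contains every $\omega(t)$. Apply Theorem \ref{thm:main} to $\mu_0=\omega^0$ and $\mu_1$.\qed

\end{document}
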